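\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
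\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\pt}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}

\title[The branch set of multiple valued harmonic maps]{Rectifiability of the branch set of multiple valued harmonic maps into manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an energy minimizing $Q$-valued map from a domain of $\R^m$ into a compact Riemannian manifold is a superposition of smooth harmonic maps outside a closed, countably $(m-2)$-rectifiable set. This extends Almgren's regularity theorem to curved targets and answers a question of Hirsch. For $m=2$ the singular points are isolated, and the map comes from a smooth harmonic map on a branched cover of the domain. For H\"older continuous stationary maps the singular set is countably $(m-1)$-rectifiable. The main step is a quantitative unique continuation theorem for the distance between the sheets.
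\end{abstract}

\maketitle

\section{Introduction}

The central result of Almgren's theory of multiple valued functions \cite{Alm,DS} states that a minimizer $u\colon\Omega\subset\R^m\to\A_Q(\R^n)$ of the Dirichlet energy consists of $Q$ classical harmonic functions outside a closed set of dimension at most $m-2$. This set is discrete when $m=2$, by De Lellis and Spadaro \cite{DS}. It is countably $(m-2)$-rectifiable in general, by De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV} and by Krummel and Wickramasekera \cite{KW}. Stuvard \cite{Stu} obtained the dimension bound for multiple valued Jacobi fields.

Much less is known when $\R^n$ is replaced by a smooth compact Riemannian manifold $\N$ without boundary. Here there are two singular sets. The smaller one, $\sing_H(u)$, consists of the points having no neighborhood on which $u$ is H\"older continuous. The larger one, $\sing(u)$, is Almgren's. Its complement is the open set of points near which $u=\sum_\ell\pt{f_\ell}$, where the $f_\ell$ are smooth harmonic maps and any two of them are either identical or nowhere equal. After work of Zhu \cite{Zhu} on spheres, the first set was described by Hirsch and by Hirsch, Stuvard and Valtorta, who extended the theorems of \cite{SU} and \cite{NV} respectively.

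\begin{theorem}[\cite{Hir,HSV}]\label{th_known}
If $u\in W^{1,2}_{loc}(\Omega,\A_Q(\N))$ is energy minimizing, then $\sing_H(u)$ is empty for $m=2$ and countably $(m-3)$-rectifiable for $m\geq3$.
\end{theorem}

This says nothing about the points where the sheets branch or touch, and it even allows $\sing(u)$ to have positive Lebesgue measure. In the introduction of \cite{Hir}, the size of $\sing(u)$ is singled out as a ``pressing open question''. Our main goal is to answer it.

\begin{theorem}\label{th_min}
Let $u\in W^{1,2}_{loc}(\Omega,\A_Q(\N))$ be energy minimizing. Then $\sing(u)$ is countably $(m-2)$-rectifiable, and in particular it has Hausdorff dimension at most $m-2$. Moreover, every $x_0\in\sing(u)\setminus\sing_H(u)$ has a neighborhood $U$ such that, for some constant $C$,
\begin{equation}\label{eq_mink}
\Vol\big(B_r(\{x\in U:\#\spt u(x)=\#\spt u(x_0)\})\big)\leq Cr^2\qquad\text{for }0<r\leq1.
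\end{equation}
\end{theorem}

The dimension is optimal. Indeed, a square flat torus has a $1$-Lipschitz retraction onto a small square, so the standard example $(z,y)\in\C\times\R^{m-2}\mapsto\sum_{\xi^2=z}\pt\xi$ is, near the origin, a minimizer into the torus. We do not prove that the whole of $\sing(u)$ has locally finite measure. To our knowledge this is open for $Q\geq3$ even in the flat case. In two dimensions, however, the description is complete.

\begin{theorem}\label{th_2d}
Let $u$ be an energy minimizing map from $\Omega\subset\R^2$ into $\A_Q(\N)$, or the restriction to $\Omega=\mathbb S^2$ of a $0$-homogeneous minimizer on $\R^3$. Then $\sing(u)$ is discrete. There are a possibly disconnected Riemann surface $\Sigma$, a holomorphic branched covering $\pi\colon\Sigma\to\Omega$ of degree $Q$ and a smooth harmonic map $f\colon\Sigma\to\N$ such that, counting multiplicities,
\[
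u(z)=\sum_{P\in\pi^{-1}(z)}\pt{f(P)}.
\]
\end{theorem}

In \cite[Section 9]{HSV} a branched covering of $\mathbb S^2$ by a torus is used as a boundary datum to produce tangent maps which are not sums of classical ones. Theorem \ref{th_2d} shows that in three dimensions every tangent map comes from a branched covering of the sphere.

Most of our argument uses only the variational equations, and it also gives the following.

\begin{theorem}\label{th_stat}
If $u\in W^{1,2}_{loc}(\Omega,\A_Q(\N))$ is stationary, then $\sing(u)\setminus\sing_H(u)$ is countably $(m-1)$-rectifiable, and near each of its points \eqref{eq_mink} holds with $Cr$ in place of $Cr^2$.
\end{theorem}

This is optimal for $\pt{x_1}+\pt{-x_1}$. For stationary maps into $\A_Q(\R^n)$, H\"older continuity and the dimension bound $m-1$ are due to Hirsch and Spolaor \cite{HS} when $m=2$ and to Lee \cite{Lee} when $m\geq3$. Taking for $\N$ a manifold which contains a large flat ball, we deduce that \emph{the singular set of every Dirichlet stationary $Q$-valued function is countably $(m-1)$-rectifiable}, as was expected in \cite{HS} for $m=2$.

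\vspace{3mm}
Almgren's proof begins by subtracting the average $\eta$ of the sheets, which is harmonic, and then studies the zeros of the remainder $w$. For a curved target $\eta$ need not even be Lipschitz. One can show that $w$ almost minimizes the flat energy with a H\"older error, but such a property alone is too weak for unique continuation. The main problem is therefore to exclude that $w$ vanishes to infinite order.

On a given ball we replace $\eta$ by a smooth harmonic map $\phi$ with nearly the same boundary values. A maximum principle shows that $\eta-\phi$ is \emph{quadratic} in the size of $w$, and the frequency of $u-\phi$ is almost monotone however large it is. This controls $w$ until its size has dropped from $h$ to $h^{1+\gamma}$, where a new center is needed. We change center along a sequence of annuli which are very thin at first and whose logarithmic widths grow geometrically. The losses are then summable, and we obtain a doubling inequality for $w$ at all scales. After that, $w$ itself has an almost monotone frequency, to which we apply the method of Naber and Valtorta \cite{NV} in a form modeled on \cite{DMSV,HSV}.

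The use of scale dependent centers goes back to Almgren's center manifold \cite{Alm,DS2}. Exact solutions fitted at each scale appear in recent work on stationary varifolds \cite{BDF,OAI}. The splitting of a harmonic map into a regular and an almost minimizing singular component was used by Daskalopoulos and Mese \cite{DM} for non-positively curved complexes, where the maps are Lipschitz; see \cite{SS} for rectifiability in that setting.

\vspace{3mm}
The paper is organized as follows. Section \ref{sec_prel} reduces Theorems \ref{th_min} and \ref{th_stat} to a local statement. The centers are constructed in Section \ref{sec_center}, and the doubling inequality is proved in Section \ref{sec_uc}. Sections \ref{sec_freq}--\ref{sec_cov} contain the frequency of $w$, the estimate of the Jones numbers and the covering argument. Theorem \ref{th_2d} is proved in Section \ref{sec_2d}.

\section{Notation and preliminaries}\label{sec_prel}

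We assume $m\geq2$, embed $\N$ isometrically in $\R^N$, and denote by $\Pi$ the nearest point projection onto $\N$. For $p\in\N$ and a linear map $P\colon\R^m\to T_p\N$ we put $\bA(p,P)=\sum_iA_p(Pe_i,Pe_i)$, where $A$ is the second fundamental form. We extend $\bA$ to a smooth function on $\R^N\times\R^{N\times m}$ which is quadratic in $P$ and compactly supported in $p$. Balls without a center are centered at $0$, and $B_r(S)$ is the $r$-neighborhood of a set $S$. We write $h_f(y,r)$ for the square root of the mean of $|f|^2$ over $\partial B_r(y)$.

\subsection{Multiple valued functions}
We follow \cite{DS} for the metric space $(\A_Q(\R^N),\G)$ and its Sobolev maps $f=\sum_\ell\pt{f_\ell}$. In particular $|f|^2=\sum_\ell|f_\ell|^2$ and $|Df|^2=\sum_\ell|Df_\ell|^2$, and scalar products such as $\langle f,D_if\rangle$ are also summed over the sheets. We say that $f$ is \emph{average free} if $\sum_\ell f_\ell=0$. We need two groups of facts from \cite{DS}.

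\begin{itemize}
\item[(F1)] There are a bi-Lipschitz embedding $\boldsymbol\xi$ of $\A_Q(\R^N)$ into a Euclidean space and a Lipschitz retraction $\boldsymbol\rho$ onto its image \cite[Theorem 2.1]{DS}. Hence, for Lipschitz $0\leq\chi\leq1$, the interpolation $[f,g]_\chi=\boldsymbol\xi^{-1}\boldsymbol\rho\big(\chi\boldsymbol\xi(f)+(1-\chi)\boldsymbol\xi(g)\big)$ satisfies
\[
|[f,g]_\chi|\leq C(|f|+|g|),\qquad|D_i[f,g]_\chi|\leq C\big(|D_if|+|D_ig|+|D_i\chi|\G(f,g)\big).
\]
\item[(F2)] Dir-minimizers into $\A_Q(\R^N)$ with given trace exist. A Dir-minimizer $f$ is continuous, its average is harmonic, $|f|$ obeys the maximum principle, and $\dim_\Ha\sing(f)\leq m-2$. If the domain is connected and $f$ is average free and not identically zero, then $\dim_\Ha\{|f|=0\}\leq m-2$ \cite[Theorem 0.8 and Chapter 3, in particular Proposition 3.22]{DS}.
\end{itemize}

\subsection{Stationary and minimizing maps}
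Put $S(f)_{ih}=|Df|^2\delta_{ih}-2\langle D_if,D_hf\rangle$ and $A_\ell=\bA(u_\ell,Du_\ell)$. As in \cite{HSV}, a map $u\in W^{1,2}_{loc}(\Omega,\A_Q(\N))$ is \emph{stationary} if $\Div S(u)=0$ in the sense of distributions and
\begin{equation}\label{eq_outer}
\int\sum_\ell\langle Du_\ell,D(Y(x,u_\ell))\rangle+\langle A_\ell,Y(x,u_\ell)\rangle=0
\end{equation}
for all $Y\in C^1(\Omega\times\R^N,\R^N)$ with compact support in $x$. It is \emph{energy minimizing} if no $\A_Q(\N)$-valued perturbation supported in a ball $B\Subset\Omega$ lowers $\int_B|Du|^2$. Minimizers are stationary \cite{Hir}.

\subsection{Main theorem on the collapsed set}
The equation $\Div S(u)=0$ does not pass to separated groups of sheets \cite{HS}, so we treat all the groups together.

\begin{assumption}\label{ass}
Let $0<\alpha<1$. The map $u\in W^{1,2}(B_8,\A_Q(\N))$ is stationary and $u=\sum_{j=1}^Ju^j$, where the \emph{clusters} $u^j$ are $Q_j$-valued and take values in pairwise disjoint compact sets. Moreover $u^j(0)=Q_j\pt{p^j}$ and
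\[
\sum_j\G(u^j(x),u^j(x'))^2\leq\e^2|x-x'|^{2\alpha}\qquad\text{for }x,x'\in B_8,
\]
where $\e=\e(m,\N,Q,\alpha)>0$ is small enough for the arguments of Sections \ref{sec_center} and \ref{sec_uc}.
\end{assumption}

Given single valued maps $\psi^1,\dots,\psi^J$, we put $\psi_\ell=\psi^j$ when the sheet $u_\ell$ belongs to $u^j$. We regard $\psi=(\psi_\ell)_\ell$ as a map into $\R^{NQ}$, and $u-\psi$ as the family of $J$ multiple valued maps with sheets $u_\ell-\psi_\ell$. Let $\eta^j$ be the average of $u^j$ in $\R^N$, and set
\[
w=u-\eta,\qquad Z=\{x\in\overline B_1:|w(x)|=0\}.
\]
Each $w^j$ is average free, and $|w|$ is $\alpha$-H\"older with constant $\e$.

\begin{definition}\label{def_am}
We say that $w$ is \emph{almost minimizing}, with constant $L$, if
\begin{equation}\label{eq_am}
\int_B|Dw^j|^2\leq\int_B|Dg|^2+L(M+s^\alpha)\int_B|Dw^j|^2+Ls^{m-2+\alpha}M^2,\qquad M=\sup_B|w|,
\end{equation}
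for every $j$, every $B=B_s(x)\subset B_2$ with $s\leq\frac14$, and every $g\in W^{1,2}(B,\A_{Q_j}(\R^N))$ with the same trace as $w^j$.
\end{definition}

We will see in Lemma \ref{lem_am} that this holds when $u$ is minimizing. From now on, $k=m-2$ if $w$ is assumed to be almost minimizing, and $k=m-1$ otherwise.

\begin{theorem}\label{th_main}
Let $u$ satisfy Assumption \ref{ass} and
\begin{equation}\label{eq_Lambda}
0<\int_{B_8}|w|^2\leq\Lambda\int_{B_1}|w|^2.
\end{equation}
There is $C$, depending only on $m,\N,Q,\alpha,\Lambda$, and on $L$ if $k=m-2$, such that for $0<r\leq1$:
\begin{itemize}
\item[$(i)$] $0<\sup_{B_{2r}(y)}|w|^2\leq Cr^{-m}\int_{B_r(y)}|w|^2$ for every $y\in Z$;
\item[$(ii)$] $\Vol(B_r(Z))\leq Cr^{m-k}$. Moreover, $Z$ is $k$-rectifiable.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{th_min} and \ref{th_stat}]
Let $x_0\in\sing(u)\setminus\sing_H(u)$ and $J=\#\spt u(x_0)$. For small $s$, the map $u(x_0+s\,\cdot)$ satisfies Assumption \ref{ass} for some $\alpha$, and $Z$ is the set of points of $\overline B_1$ where it has exactly $J$ values. If $w$ vanished in $B_1$, the $\eta^j$ would be continuous weakly harmonic maps, hence smooth, and $x_0$ would be regular. So \eqref{eq_Lambda} holds for some $\Lambda$, and Theorem \ref{th_main} gives the volume bounds. For each $J$, countably many of these sets $Z$ cover the points of $\sing(u)\setminus\sing_H(u)$ with $J$ values, which gives rectifiability. For minimizers, $\sing_H(u)$ is $\Ha^{m-2}$-null by Theorem \ref{th_known}.
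\end{proof}

Part $(i)$ is proved in Section \ref{sec_uc} and part $(ii)$ in Section \ref{sec_cov}.

\section{Harmonic centers}\label{sec_center}

In this section and the next, Assumption \ref{ass} is in force and constants depend only on $m,\N,Q,\alpha$ unless we say otherwise. We freely use the classical chain rule for the Laplacian of a smooth function of a map in $W^{1,2}\cap L^\infty$ with Laplacian in $L^1$.

\subsection{Subharmonic quantities}
Test \eqref{eq_outer} with fields which equal $\chi(x)e_i$ or $\chi(x)p$ near the values of one cluster and vanish near the others. We find that $\Delta\eta^j$ is the average of $A_\ell$ over the $j$-th cluster, and that $\frac12\Delta|u|^2=|Du|^2+\sum_\ell\langle u_\ell,A_\ell\rangle$. Since $|u-\psi|^2=|u|^2-2\langle\eta,\psi\rangle+|\psi|^2$, it follows that
\begin{equation}\label{eq_lap}
\tfrac12\Delta|u-\psi|^2=|D(u-\psi)|^2+\sum_\ell\langle u_\ell-\psi_\ell,A_\ell-\Delta\psi_\ell\rangle
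\end{equation}
whenever $\psi^j\in W^{1,2}\cap L^\infty$ and $\Delta\psi^j\in L^1$. For $\psi=\eta$ we may replace $\Delta\eta_\ell$ by $\bA(\eta_\ell,D\eta_\ell)$, because each $w^j$ is average free. Hence
\begin{equation}\label{eq_lapw}
\big|\tfrac12\Delta|w|^2-|Dw|^2\big|\leq C\big(|Du||w||Dw|+|Du|^2|w|^2\big).
\end{equation}
The last term can be absorbed by a weight, as in the maximum principle of J\"ager and Kaul \cite{JK}.

\begin{lemma}\label{lem_weight}
Let $f,q\geq0$ belong to $W^{1,2}\cap L^\infty$ on a ball, with $\Delta f^2,\Delta q\in L^1$. Suppose that for some functions $\be\geq0$ and $\Psi\geq|Df|$,
\[
q\leq C\e^2,\qquad|Dq|^2\leq C\e^2\be,\qquad\Delta q\geq\be,\qquad\Delta f^2\geq c\Psi^2-C\be f^2.
\]
If $K=C+1$ and $\e$ is small depending on $c,C$, then $1\leq e^{Kq}\leq2$ and $\Delta(e^{Kq}f^2)\geq\frac c2\Psi^2$.
\end{lemma}

\begin{proof}
We have $e^{-Kq}\Delta(e^{Kq}f^2)\geq c\Psi^2-4K\sqrt C\,\e\,\Psi f\sqrt\be+\be f^2$. Apply Young's inequality.
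\end{proof}

\begin{corollary}\label{cor_basic}
We have $h_w(x,s)\leq2h_w(x,r)$ if $s\leq r$ and $B_r(x)\Subset B_8$. If $B_{2r}(x)\subset B_8$, then
\begin{gather}
\sup_{B_r(x)}|w|^2+r^{2-m}\int_{B_r(x)}|Dw|^2\leq Cr^{-m}\int_{B_{2r}(x)}|w|^2,\label{eq_cacc}\\
\int_{B_r(x)}|Du|^2\leq Cr^{m-2+2\alpha}.\label{eq_morrey}
\end{gather}
\end{corollary}

\begin{proof}
By \eqref{eq_lap} and \eqref{eq_lapw}, Lemma \ref{lem_weight} applies on $B_8$ with $q=|u-\eta(0)|^2$, $\be=|Du|^2$, $f=|w|$ and $\Psi=|Dw|$. This gives the first two claims. On $B_{2r}(x)$ the values of $u$ lie in the closed $2\e r^\alpha$-neighborhood of $\spt u(x)$. Choose a point $p_i$ in each component of this set, and test \eqref{eq_outer} with a field equal to $\chi^2(p-p_i)$ near that component, where $\chi$ is a cutoff. The components have diameter at most $C\e r^\alpha$, so the curvature term is absorbed and \eqref{eq_morrey} follows.
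\end{proof}

\subsection{Construction of the center}

\begin{proposition}\label{prop_center}
Let $y\in Z$, $0<R\leq4$, $B=B_R(y)$, $\omega=\e R^\alpha$ and $\sigma=\max_{\partial B}|w|$. There are smooth harmonic maps $\phi^j\colon B\to\N$ such that $v=u-\phi$ and $\zeta=\eta-\phi$ have the following properties.
\begin{itemize}
\item[$(a)$] $|D\phi|\leq C\omega/\dist(\cdot,\partial B)$ and $|v|\leq C\sigma$ in $B$.
\item[$(b)$] $h_\zeta(y,r)\leq C\sigma h_w(y,R)$ for $r<R$, and $\int_{B_{R/2}(y)}|D\zeta|^2\leq CR^{m-2}\sigma^4$.
\item[$(c)$] $h_v(y,s)\leq2h_v(y,r)$ for $s\leq r<R$.
\item[$(d)$] $\Delta|v|^2$ and $\Div S(v)$ are locally integrable, and
\begin{align}
\big|\tfrac12\Delta|v|^2-|Dv|^2\big|&\leq C|v|\big(|Dv|^2+|D\phi||Dv|+|D\phi|^2|v|\big),\label{eq_lapv}\\
|\Div S(v)|&\leq C|D\phi|\big(|Dv|^2+|D\phi|^2|v|^2\big).\label{eq_divv}
\end{align}
\end{itemize}
\end{proposition}

We call $\phi$ the \emph{center} on $B$. Since each $w^j$ is average free,
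\begin{equation}\label{eq_split}
|v|^2=|w|^2+|\zeta|^2,\qquad|Dv|^2=|Dw|^2+|D\zeta|^2,\qquad S(v)=S(w)+S(\zeta).
\end{equation}

\begin{proof}
On $B$, the map $\Pi\circ\eta^j$ takes values in a geodesic ball of radius $C\omega$ about $\eta^j(y)\in\N$. By Hildebrandt, Kaul and Widman \cite{HKW}, there is a harmonic map $\phi^j\in W^{1,2}(B)\cap C^\infty(B)$ into this small ball with the same trace as $\Pi\circ\eta^j$. By the Caccioppoli inequality its rescaled energy on interior balls is at most $C\omega^2$. The small energy gradient estimate \cite[Theorem 2.2]{Sch} then gives the bound on $D\phi$.

\emph{Step 1: proof of $(c)$ and $(d)$.} Since $\Delta\phi_\ell=\bA(\phi_\ell,D\phi_\ell)$, we have
\begin{equation}\label{eq_diffA}
|A_\ell-\Delta\phi_\ell|\leq C\big(|Dv|^2+|D\phi||Dv|+|D\phi|^2|v|\big),
\end{equation}
and \eqref{eq_lapv} follows from \eqref{eq_lap}. Both $S(u)$ and $S(\phi)$ are divergence free, and the mixed terms of $S(u-\phi)$ involve $u$ only through $\eta$. As $\phi$ is smooth, we can differentiate them and get
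\[
(\Div S(v))_i=2\sum_\ell\big(\langle A_\ell,D_i\phi_\ell\rangle+\langle\Delta\phi_\ell,D_iu_\ell\rangle\big)=-2\sum_\ell\langle A_\ell-\Delta\phi_\ell,D_iv_\ell\rangle.
\]
The second equality uses $A_\ell\perp D_iu_\ell$ and $\Delta\phi_\ell\perp D_i\phi_\ell$. Where $|Dv|\geq|D\phi|$, the first expression gives \eqref{eq_divv}. Elsewhere the second one does, by \eqref{eq_diffA}.

Put $\be=|Du|^2+|D\phi|^2$ and $q=|u-\eta(y)|^2+|\phi-\eta(y)|^2$. They satisfy the first three conditions of Lemma \ref{lem_weight}. By \eqref{eq_lapv} and $|Dv|\leq C\sqrt\be$, the lemma applies to $f=|v|$, and this gives $(c)$.

\emph{Step 2: the quadratic estimate.} Expand $A_\ell$ to second order about $(\eta_\ell,D\eta_\ell)$. The linear terms average to zero on each cluster, so $|\Delta\eta_\ell-\bA(\eta_\ell,D\eta_\ell)|\leq C(|Dw|^2+\be|w|^2)$. Thus
\[
|\Delta\zeta|\leq C_1\big(|Dw|^2+\be|w|^2+\sqrt\be\,|D\zeta|+\be|\zeta|\big).
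\]
For $\delta>0$ let $z=(|\zeta|^2+\delta^2)^{1/2}$ and $f=z+(C_1+1)|w|^2$. Then $|Dz|\leq|D\zeta|$ and $\Delta z\geq z^{-1}(|D\zeta|^2-|Dz|^2)-|\Delta\zeta|$. By \eqref{eq_lapw}, $\Delta|w|^2\geq|Dw|^2-C\be|w|^2$. Since $f\geq z$, we obtain
\[
\tfrac12\Delta f^2\geq\Gamma-Cf\sqrt\be\,|D\zeta|-C\be f^2,\qquad\Gamma:=|Df|^2+\big(|D\zeta|^2-|Dz|^2\big)+f|Dw|^2.
\]
The three terms of $\Gamma$ are non-negative, and $|Dz|^2\leq2|Df|^2+C|w|^2|Dw|^2\leq C\Gamma$. Hence $\Psi^2:=|Df|^2+|D\zeta|^2\leq C\Gamma$, and $\Delta f^2\geq c\Psi^2-C\be f^2$ with constants independent of $\delta$. By Lemma \ref{lem_weight},
\[
\Delta(e^{Kq}f^2)\geq\tfrac c2|D\zeta|^2\qquad\text{in }B.
\]
On $\partial B$ we have $\zeta^j=\eta^j-\Pi(\eta^j)$. Averaging the identity $u_\ell=\Pi(\eta_\ell+w_\ell)$ over a cluster shows that $|\zeta|\leq C|w|^2$ there. So $f\leq C|w|^2+\delta$ on $\partial B$. We now use the maximum principle, the monotonicity of spherical means and a cutoff function, and let $\delta\to0$. The first gives $|\zeta|+|w|^2\leq C\sigma^2$ in $B$, which completes $(a)$. The other two give $(b)$.
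\end{proof}

\subsection{Almost minimality}

\begin{lemma}\label{lem_am}
If $u$ is energy minimizing, then $w$ is almost minimizing with $L=L(m,\N,Q,\alpha)$.
\end{lemma}

\begin{proof}
Let $B,s,M,j$ be as in Definition \ref{def_am}. For $p$ near $\N$ consider the quadratic form $\mathbf g_p(P)=|D\Pi_pP|^2+|P-D\Pi_pP|^2$, which equals $|P|^2$ if $p\in\N$. For an average free $Q_j$-valued map $g$ with $|g|\leq CM$, put
\[
\cF(g)=\int_B\sum_\ell\mathbf g_{\eta^j+g_\ell}(D\eta^j+Dg_\ell).
\]
Then $\cF(w^j)=\int_B|Du^j|^2$, and $\cF(g)$ is at least the energy of $\sum_\ell\pt{\Pi(\eta^j+g_\ell)}$. In the Taylor expansion of the integrand, the terms linear in $(g_\ell,Dg_\ell)$ sum to zero. Together with \eqref{eq_morrey} this gives
\begin{equation}\label{eq_taylor}
\begin{split}
\Big|\cF(g)-\cF(0)-\int_B|Dg|^2\Big|&\leq C\int_B\big(M^2|Du|^2+M|Du||Dg|+M|Dg|^2\big)\\
&\leq C(M+s^\alpha)\int_B|Dg|^2+Cs^{m-2+\alpha}M^2.
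\end{split}
\end{equation}
It suffices to prove \eqref{eq_am} when $g$ is Dir-minimizing. By (F2), $g$ is then average free, $|g|\leq M$ and $\int_B|Dg|^2\leq\int_B|Dw^j|^2$. The minimality of $u$ gives $\cF(w^j)\leq\cF(g)$, and we apply \eqref{eq_taylor} to both sides.
\end{proof}

\section{Quantitative unique continuation}\label{sec_uc}

\subsection{The frequency relative to a center}
The next computation is of Garofalo--Lin type \cite{GL}. It is essential that its constants do not depend on the size of the frequency.

\begin{lemma}\label{lem_freqv}
In the setting of Proposition \ref{prop_center}, put $b(t)=t-\log h_v(y,Re^{-t})$ for $t>0$. On the interval where $b$ is finite, the function $F(t)=b'(t)+(e^t-1)^{-1}$ is positive and locally absolutely continuous, and
\[
(\log F)'\leq C\Big(\frac\omega t+\sigma F\Big).
\]
\end{lemma}

\begin{proof}
We only use $(a)$, $(c)$ and $(d)$, so we may rescale to $y=0$, $R=1$. For $r=e^{-t}$ set
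\begin{gather*}
\sH=r^{1-m}\int_{\partial B_r}|v|^2,\qquad\sG=r^{3-m}\int_{\partial B_r}|\partial_rv|^2,\qquad\sP=r^{3-m}\int_{\partial B_r}|Dv|^2,\\
\sE=\frac{r^{2-m}}2\int_{B_r}\Delta|v|^2,\qquad\sD=r^{2-m}\int_{B_r}|Dv|^2,\qquad\sU=r^{2-m}\int_{B_r}|D\phi|^2|v|^2.
\end{gather*}
For a.e. $r$ we have $\sE=r^{2-m}\int_{\partial B_r}\langle v,\partial_rv\rangle$. Hence $r\partial_r\sH=2\sE$ and, with $I=\sE/\sH$, we can write $\sG=(I^2+Y^2)\sH$ for some $Y\geq0$. Put $\kappa=(1-r)^{-1}$ and $\nu=\omega r\kappa$. Then $F=I+\kappa$, $\nu\leq\omega/t$, and $r|D\phi|\leq C\nu$ on $B_r$.

By $(a)$ and $(c)$,
\[
\sU\leq C\omega^2r\,\sH\int_0^r(1-s)^{-2}\,ds=C\omega^2r^2\kappa\,\sH.
\]
By \eqref{eq_lapv}, $|\sD-\sE|\leq C(\sigma\sD+\sqrt{\sD\sU}+\sU)$, and so $\sD\leq2\sE+C\sU$. As $\omega$ is small, this gives $I\geq-\kappa/2$. Therefore $F\geq\kappa/2\geq1/2$, $|I|\leq F$, $\nu\leq F$, and
\[
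\sD+\sU\leq CF\sH,\qquad|\sD-\sE|\leq C(\sigma+\nu)F\sH.
\]
The divergence theorem for the field $S(v)x$ on $B_r$ and \eqref{eq_divv} give, for a.e. $r$,
\[
|\sP-2\sG-(m-2)\sD|\leq C\nu(\sD+\sU)\leq C\nu F\sH.
\]
In particular $\sP\leq C(Y^2+F^2)\sH$. Finally, \eqref{eq_lapv} on $\partial B_r$ yields
\[
|r\partial_r\sE+(m-2)\sE-\sP|\leq C\big(\sigma\sP+\nu\sqrt{\sH\sP}+\nu^2\sH\big).
\]
Combining these estimates, we get
\[
r\partial_rI=\frac{r\partial_r\sE}\sH-2I^2\geq2Y^2-C\big(\sigma Y^2+\nu Y+\sigma F^2+\nu F\big)\geq-C(\nu+\sigma F)F.
\]
Since $\kappa$ increases with $r$ and $\partial_t=-r\partial_r$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th_main}$(i)$}
Fix $y\in Z$. For $t\geq0$ put
\[
a(t)=t-\log h_w(y,4e^{-t})\in(0,\infty],\qquad\sigma(t)=\max_{\partial B_{4e^{-t}}(y)}|w|.
\]
We have $a\geq-\log(4\e)$, so $a$ is as large as we wish. By Corollary \ref{cor_basic},
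\begin{equation}\label{eq_amon}
a(t)\leq a(t')+1\qquad\text{for }t\leq t'.
\end{equation}
By H\"older continuity, $\sigma\leq e^{-\alpha t}$, and $|w|\geq\sigma/2$ within distance $\sigma^{1/\alpha}$ of a point where the maximum is attained. The latter gives $h_w^2\geq c\,\sigma^{2+(m-1)/\alpha}$. Taking a geometric mean of these two upper bounds for $\sigma$, we find $\gamma=\gamma(m,\alpha)\in(0,1)$ such that
\begin{equation}\label{eq_sigma}
\sigma(t)\leq Ce^{-\gamma a(t)}.
\end{equation}
Define $\theta>0$ by $(1+\theta)^4=1+\gamma/2$, and let $\lambda=1+\theta/4$.

\emph{Step 1: choice of the radii.} Since $B_1\subset B_2(y)$, Corollary \ref{cor_basic} and \eqref{eq_Lambda} show that $a$ is finite on $[0,\log2]$ and that $a(\log2)-a(0)\leq n$ for a positive integer $n=n(\Lambda)$. Let $\delta=(\log2)/(3n)$. There is an interval $[t_0,t_0+3\delta]\subset[0,\log2]$ with $a(t_0+3\delta)\leq a(t_0)+1$. Set
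\[
\tau_i=\delta\lambda^i,\qquad t_{i+1}=t_i+\tau_i,\qquad a_i=a(t_i),\qquad s_i=\frac{a_{i+1}-a_i+3}{\tau_i}.
\]
We claim that for all $i\geq0$
\begin{equation}\label{eq_ind}
a_{i+1}\leq(1+\theta)a_i.
\end{equation}
By \eqref{eq_amon}, $a_1-a_0$ and $a_2-a_1$ are at most $3$, so the claim holds for $i=0,1$ if $\e$ is small.

\emph{Step 2: the induction.} Let $i\geq1$, and assume \eqref{eq_ind} for $i-1$ and $i$. Take the center on the ball of radius $4e^{-t_{i-1}}$ about $y$, and put $b(t)=t-\log h_v(y,4e^{-t})$ for $t>t_{i-1}$. By \eqref{eq_split}, Proposition \ref{prop_center}$(b)$ and \eqref{eq_sigma},
\[
e^{-2a(t)}\leq e^{-2b(t)}\leq e^{-2a(t)}+Ce^{-2(1+\gamma)a_{i-1}}.
\]
Since $a_{i-1}$ is large, we have $0\leq b\leq a$, and
\begin{equation}\label{eq_ab}
a(t)\leq b(t)+1\qquad\text{whenever}\quad b(t)\leq(1+\theta)^4a_{i-1}.
\end{equation}
On $[t_i,t_{i+1}]$ we have $b\leq a_{i+1}+1\leq(1+\theta)^3a_{i-1}$. Let $T\in(t_{i+1},t_{i+2}]$ be the largest number such that $b\leq(1+\theta)^4a_{i-1}$ on $[t_i,T]$.

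Apply Lemma \ref{lem_freqv}, with time counted from $t_{i-1}$. We have $0\leq F-b'\leq(t-t_{i-1})^{-1}$, and the integral of the last function over $[t_i,t_{i+2}]$ is $\log(1+\lambda+\lambda^2)<2$. Using also \eqref{eq_ab}, we get
\[
\int_{t_i}^TF\leq Ca_{i-1},\qquad\int_{t_i}^{t_{i+1}}F\leq a_{i+1}-a_i+3=s_i\tau_i.
\]
By \eqref{eq_sigma}, $\sigma(t_{i-1})a_{i-1}\leq C\sigma(t_{i-1})^{1/2}$. Hence the lemma gives $F(t')\leq K_iF(t)$ for $t_i\leq t\leq t'\leq T$, where
\begin{equation}\label{eq_K}
\log K_i=C\e^{1/2}e^{-\alpha t_{i-1}/2}.
\end{equation}
Averaging over $t\in[t_i,t_{i+1}]$, we find $b'\leq F\leq K_is_i$ on $[t_{i+1},T]$. By \eqref{eq_ab},
\begin{equation}\label{eq_slope}
a(t')-a(t)\leq K_is_i(t'-t)+1\qquad\text{for }t_{i+1}\leq t\leq t'\leq T.
\end{equation}
For small $\e$ we have $K_i\lambda\leq1+\theta/2$. By the induction hypothesis, $a_{i+1}-a_i\leq\frac\theta{1+\theta}a_{i+1}$. Therefore
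\[
a(T)-a_{i+1}\leq\Big(1+\frac\theta2\Big)\Big(\frac\theta{1+\theta}a_{i+1}+3\Big)+1\leq\theta a_{i+1},
\]
because $a_{i+1}$ is large. So $b(T)\leq a(T)\leq(1+\theta)^3a_{i-1}$, which by continuity forces $T=t_{i+2}$. This proves \eqref{eq_ind} for $i+1$. None of the conditions imposed on $\e$ involves $\Lambda$.

\emph{Step 3: conclusion.} By \eqref{eq_slope} we have $s_{i+1}\leq K_is_i+4/\tau_{i+1}$. Now $s_1\leq6/\delta$ and $\sum_i\tau_i^{-1}\leq C/\delta$. Since $t_i\geq i\delta$, \eqref{eq_K} gives $\prod_iK_i\leq C(\Lambda)$. Hence $s_i\leq C(\Lambda)$ for all $i\geq1$. As $\tau_i\geq\delta$, \eqref{eq_slope} implies $a(t+\log2)-a(t)\leq C(\Lambda)$ for $t\geq t_2$. For $t\leq t_2\leq\log2$ the same bound then follows from \eqref{eq_amon} and Step 1. In other words,
\[
0<h_w(y,r)\leq C(\Lambda)h_w(y,r/2)\qquad\text{for }0<r\leq4.
\]
For $r\leq1$, Corollary \ref{cor_basic} now gives
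\[
\sup_{B_{2r}(y)}|w|^2\leq Ch_w(y,4r)^2\leq C(\Lambda)h_w(y,r/2)^2\leq C(\Lambda)r^{-m}\int_{B_r(y)}|w|^2,
\]
which is the assertion. \qed

\section{The mollified frequency and its monotonicity}\label{sec_freq}

In Sections \ref{sec_freq}--\ref{sec_cov} the hypotheses of Theorem \ref{th_main} are in force, and constants have the dependence stated there. Using a polynomial weight as in \cite{Kuk}, for $y\in Z$ and $0<r\leq1$ we define
\begin{gather*}
H(y,r)=\int_{B_r(y)}|w|^2,\qquad I(y,r)=\frac1{H(y,r)}\int_{B_r(y)}\frac{r^2-|x-y|^2}2|Dw|^2,\\
W(y,r)=\frac1{H(y,r)}\int_{B_r(y)}\sum_\ell\big|Dw_\ell\cdot(x-y)-I(y,r)w_\ell\big|^2.
\end{gather*}

\begin{proposition}\label{prop_mono}
There is $C_0$ such that $\Theta(y,r)=I(y,r)+C_0r^\alpha$ satisfies $\alpha\leq\Theta\leq C$ and, for $0<s<r\leq1$,
\begin{gather}
\int_s^rW(y,t)\frac{dt}t\leq\Theta(y,r)-\Theta(y,s),\label{eq_mono}\\
\Big|\log\frac{r^{-m}H(y,r)}{s^{-m}H(y,s)}-2\int_s^r\Theta(y,t)\frac{dt}t\Big|\leq Cr^\alpha.\label{eq_growth}
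\end{gather}
\end{proposition}

\begin{proof}
Translate $y$ to $0$. Put $\chi=\frac12(r^2-|x|^2)^+$, $M=\sup_{B_{2r}}|w|\leq Cr^\alpha$, and
\[
\sD=\int\chi|Dw|^2,\qquad\sE=\int_{B_r}\langle w,Dw\cdot x\rangle,\qquad\sG=\int_{B_r}|Dw\cdot x|^2.
\]
By Theorem \ref{th_main}$(i)$, $r^mM^2\leq CH$, and so $I\leq C$ by \eqref{eq_cacc}. The divergence theorem gives $rH'=mH+2\sE$. Testing \eqref{eq_lapw} with $\chi$ and using \eqref{eq_cacc} and \eqref{eq_morrey}, we get $|\sD-\sE|\leq Cr^\alpha H$.

For $X=\chi x$, a direct computation gives $\int S(w):DX=m\sD+2\sG-r\sD'$. Take the center on $B_{2r}$. On $B_r$ we have $|D\phi|\leq Cr^{\alpha-1}$, $|v|\leq CM$ and $\int_{B_r}|Dv|^2\leq Cr^{m-2}M^2$. By \eqref{eq_split} and Proposition \ref{prop_center},
\[
\Big|\int S(w):DX\Big|\leq r^3\int_{B_r}|\Div S(v)|+Cr^2\int_{B_r}|D\zeta|^2\leq Cr^{m+\alpha}M^2\leq Cr^\alpha H.
\]
It follows that
\[
rI'=2\frac{\sG-I\sE}H+O(r^\alpha)=2W+O(r^\alpha),\qquad r\big(\log(r^{-m}H)\big)'=2I+O(r^\alpha),
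\]
which gives \eqref{eq_mono} and \eqref{eq_growth}. In particular $\Theta(y,\cdot)$ is non-decreasing, so $s^{-m}H(y,s)\geq c(r)s^{2\Theta(y,r)}$ for $s<r$, with $c(r)>0$. Since $|w|\leq s^\alpha$ on $B_s(y)$, we must have $\Theta(y,r)\geq\alpha$.
\end{proof}

\subsection{Blow-ups}
Consider a sequence of maps satisfying the hypotheses of Theorem \ref{th_main} with the same constants, points $y_i$ in their sets $Z$, and radii $r_i\to0$. Omitting the index of the maps, let
\[
w_i(x)=\frac{w(y_i+r_ix)}{(r_i^{-m}H(y_i,r_i))^{1/2}}.
\]
By Theorem \ref{th_main}$(i)$ and \eqref{eq_cacc}, the $w_i$ are bounded in $L^\infty\cap W^{1,2}$ on each ball. Along a subsequence the numbers $Q_j$ are fixed, $w_i\to w_\infty$ in $L^2_{loc}(\R^m)$, and $|w_i|\rightharpoonup f:=|w_\infty|$ in $W^{1,2}_{loc}$. We call $w_\infty$ a \emph{blow-up}. By Proposition \ref{prop_mono},
\begin{equation}\label{eq_limit}
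\int_{B_1}f^2=1,\qquad0<s^{-m}\int_{B_s}f^2\leq Cs^{2\alpha}\quad\text{for }0<s\leq1.
\end{equation}
To pass linear relations to the limit we will use that, for $\xi\in\R^m$ and $\tau\in\R$,
\begin{equation}\label{eq_kato}
\big|\xi\cdot D|w|+\tau|w|\big|^2\leq\sum_\ell|Dw_\ell\cdot\xi+\tau w_\ell|^2\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{lem_dirmin}
If $k=m-2$, each $w^j_\infty$ is average free and locally Dir-minimizing in $\R^m$.
\end{lemma}

\begin{proof}
Let $g$ agree with $w^j_\infty$ outside $B_R$, and divide $B_{R+1}\setminus B_R$ into $n$ annuli. On one of them, with outer radius $R'$, the energies of $w_\infty$ and of infinitely many $w_i$ are at most $C(R)/n$. Let $\chi$ decrease from $1$ to $0$ across this annulus. We use $[g,w_i^j]_\chi$ as a competitor on $B_{R'}$ in the rescaled inequality \eqref{eq_am}, whose error terms tend to $0$. By (F1) and lower semicontinuity, $\int_{B_R}|Dw^j_\infty|^2\leq\int_{B_R}|Dg|^2+C(R)/n$. Now let $n\to\infty$.
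\end{proof}

\begin{lemma}\label{lem_rigid}
Let $X_0,\dots,X_k$ be affine vector fields such that $X_l\cdot Df=\tau_lf$ a.e. in $B_1$, for some constants $\tau_l$. Then $X_0(0),\dots,X_k(0)$ are linearly dependent.
\end{lemma}

\begin{proof}
Call $x$ a zero of $f$ if $s^{-m}\int_{B_s(x)}f^2\to0$ as $s\to0$. By \eqref{eq_limit}, the origin is a zero. Near the origin and for short times $t$, composition with the flow of $X_l$ multiplies $f$ by $e^{\tau_lt}$, so this flow maps zeros to zeros. If the $X_l(0)$ were independent, composing the flows would give a $(k+1)$-dimensional submanifold of zeros through the origin. For $k=m-1$ this contradicts the positivity in \eqref{eq_limit}. For $k=m-2$ it contradicts Lemma \ref{lem_dirmin} and (F2).
\end{proof}

As in \cite{NV}, we say that $y_0,\dots,y_k$ \emph{$\rho$-effectively span} a $k$-plane if each $y_l$, $l\geq1$, has distance at least $\rho$ from the affine hull of the preceding points. A set containing no such points lies within distance $\rho$ of an affine space of dimension $k-1$, or is empty if $k=0$.

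\begin{proposition}\label{prop_pinch}
For all $\rho,\vartheta\in(0,1)$ there is $\delta\in(0,\frac18)$ with the following property. Let $z\in Z$, $r\leq\delta$ and $E\in\R$. Suppose that $y_0,\dots,y_k\in Z\cap B_{5r}(z)$ $\rho r$-effectively span a $k$-plane and that $E-\delta\leq\Theta(y_l,r)\leq\Theta(y_l,8r)\leq E$ for all $l$. Then $\Theta(z,\rho r)\geq E-\vartheta$.
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$, and blow up at $z$ at scale $r$. We may assume that the numbers $E$ converge to $E_\infty$ and that the rescaled points converge to affinely independent points $\bar y_l$. By \eqref{eq_mono} there are radii $s_l\in[7r,8r]$ with $W(y_l,s_l)\to0$. Moreover $I(y_l,s_l)\to E_\infty$, and $H(y_l,s_l)\leq CH(z,r)$ by Theorem \ref{th_main}$(i)$. By \eqref{eq_kato}, we get $(x-\bar y_l)\cdot Df=E_\infty f$ in $B_1$.

By Lemma \ref{lem_rigid} the $\bar y_l$ are linearly dependent, so $0$ is an affine combination of them. Hence $x\cdot Df=E_\infty f$, and $f$ is homogeneous of degree $E_\infty$ in $B_1$. By \eqref{eq_growth}, the mean of $\Theta(z,t)$ over $[\rho r/2,\rho r]$ with respect to $dt/t$ tends to $E_\infty$. By monotonicity this contradicts $\Theta(z,\rho r)<E-\vartheta$.
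\end{proof}

\section{Reifenberg theorems and the best approximating plane}\label{sec_beta}

For a finite measure $\mu$, the Jones numbers are defined by
\[
\beta_\mu(y,r)^2=\min_V\,r^{-k-2}\int_{B_r(y)}\dist(z,V)^2\,d\mu(z),
\]
where $V$ ranges over the affine $k$-planes. We quote two results, in which $k\geq1$.

\begin{theorem}[{\cite[Theorem 3.4]{NV}}]\label{th_reif}
There are $\delta_R(m)>0$ and $C_R(m)\geq1$ with the following property. Let $B_{r_z}(z)$ be finitely many disjoint balls with $z\in B_1$ and $r_z\leq1$, and let $\mu=\sum_zr_z^k\delta_z$. If
\[
\int_{B_t(x)}\int_0^t\beta_\mu(z,s)^2\frac{ds}s\,d\mu(z)\leq\delta_Rt^k\qquad\text{for all }B_t(x)\subset B_2,
\]
then $\mu(B_1)\leq C_R$.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.3]{AT}}]\label{th_at}
Let $S$ be a Borel set with $\Ha^k(S)<\infty$, and let $\mu$ be the restriction of $\Ha^k$ to $S$. If $\int_0^1\beta_\mu(z,s)^2\frac{ds}s<\infty$ for $\mu$-a.e. $z$, then $S$ is $k$-rectifiable.
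\end{theorem}

The next estimate is the analogue of those in \cite{NV,DMSV}. We handle the variation of the frequency from point to point by treating it as an extra coordinate.

\begin{theorem}\label{th_beta}
There is $r_0\in(0,\frac12)$ such that, for every $y\in Z$, every $r\leq r_0$ and every finite measure $\mu$ on $Z$,
\[
\beta_\mu(y,r)^2\leq Cr^{-k}\int_{B_r(y)}W(z,2r)\,d\mu(z).
\]
\end{theorem}

\begin{proof}
Translate $y$ to $0$. Let $f_r(x)=(r^{-m}H(0,r))^{-1/2}|w(rx)|$, and define a linear map
\[
T\colon\R^m\times\R\to L^2(B_1),\qquad T(\xi,\tau)=\xi\cdot Df_r+\tau f_r.
\]
We claim that, if $r_0$ and $c>0$ are small, the quadratic form $\|T\cdot\|^2$ has at most $k$ eigenvalues below $c$. Otherwise there are a blow-up and a $(k+1)$-dimensional space of pairs $(\xi,\tau)$ such that $\xi\cdot Df+\tau f=0$ in $B_1$. By Lemma \ref{lem_rigid} this space contains $(0,1)$. Then $f=0$ in $B_1$, contrary to \eqref{eq_limit}.

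Hence there is a $k$-dimensional subspace $V\subset\R^{m+1}$ with $c\dist(P,V)^2\leq\|TP\|^2$ for all $P$. For $z\in Z\cap B_r$ put $P(z)=(z/r,I(z,2r))$. Since $B_r\subset B_{2r}(z)$ and $H(z,2r)\leq CH(0,r)$, \eqref{eq_kato} gives
\[
\|TP(z)-x\cdot Df_r\|^2\leq CW(z,2r).
\]
We may assume $\mu(B_r)>0$. Let $\bar P$ be the mean of $P$ over $B_r$ with respect to $\mu$. Then $T\bar P$ is the mean of $TP$, and it minimizes the mean square deviation. Therefore
\[
c\int_{B_r}\dist(P(z),\bar P+V)^2\,d\mu\leq\int_{B_r}\|TP(z)-T\bar P\|^2\,d\mu\leq C\int_{B_r}W(z,2r)\,d\mu.
\]
The projection of $\bar P+V$ to $\R^m$ has dimension at most $k$, and projecting does not increase distances. The theorem follows.
\end{proof}

\section{Proof of the main theorem by covering}\label{sec_cov}

\subsection{The packing estimate}

\begin{lemma}\label{lem_pack}
There is $\vartheta>0$ with the following property. Let $R\leq r_0/4$, and let $\cD\subset Z$ be a finite set contained in a ball of radius $R$. Suppose that the balls $B_{r_z}(z)$, $z\in\cD$, are disjoint, that $r_z\leq R$, and that $\Theta(z,8R)-\Theta(z,r_z)\leq\vartheta$. Then $\sum_{z\in\cD}r_z^k\leq C_RR^k$.
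\end{lemma}

\begin{proof}
Let first $k=0$, and suppose that $z,z'\in\cD$ have distance $d>0$. Apply Theorem \ref{th_beta} to $\delta_z+\delta_{z'}$ on $B_s(z)$, and integrate over $d<s<2d$ with respect to $ds/s$. By \eqref{eq_mono} we get $1\leq C\vartheta$. So $\#\cD\leq1$ if $\vartheta$ is small.

For $k\geq1$ we show that, for all $x$ and all $t\leq R$,
\begin{equation}\label{eq_pack}
\sum\{r_z^k:z\in\cD\cap B_t(x),\ r_z\leq t\}\leq C_Rt^k.
\end{equation}
This is trivial for small $t$, so we may assume it for all radii up to $t/2$. Then, for all $x'$ and $s\leq2t$,
\begin{equation}\label{eq_coarse}
\sum\{r_z^k:z\in\cD\cap B_{2s}(x'),\ r_z\leq s\}\leq C(m)s^k.
\end{equation}
Indeed, the terms with $r_z\leq s/4$ are controlled by \eqref{eq_pack} at radius $s/4$, and by disjointness there are at most $C(m)$ others.

Let $\mu=\sum r_z^k\delta_z$, summed over the points in \eqref{eq_pack}. If $z\in\spt\mu$ and $\beta_\mu(z,s)>0$, then $B_s(z)$ contains at least two atoms, and by disjointness every atom $z'$ in it has $r_{z'}\leq s$. For $\tau\leq2t$, Theorem \ref{th_beta}, Fubini's theorem, \eqref{eq_coarse} and \eqref{eq_mono} therefore give
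\[
\int_{B_\tau(x')}\int_0^\tau\beta_\mu(z,s)^2\frac{ds}s\,d\mu(z)\leq C\int_{B_{2\tau}(x')\cap\{r_{z'}\leq\tau\}}\int_{r_{z'}}^\tau W(z',2s)\frac{ds}s\,d\mu(z')\leq C\vartheta\tau^k.
\]
If $\vartheta$ is small, Theorem \ref{th_reif} rescaled to $B_t(x)$ yields \eqref{eq_pack}.
\end{proof}

\subsection{The Minkowski bound}
Let $\rho=\rho(m)\leq1/8$ be chosen below. Take $\vartheta$ from Lemma \ref{lem_pack} and $\delta$ from Proposition \ref{prop_pinch}, put $r_1=\min\{\delta,r_0/4\}$, and fix $r\leq r_1$. For $E\in\R$, let $\sN(E)$ be the supremum of $(r/R)^k\#S$ over all $R\in[r,r_1]$ and all $r$-separated sets $S\subset Z$ which lie in a ball of radius $R$ and on which $\Theta(\cdot,8R)\leq E$. This number is finite, and it vanishes for $E\leq0$. We claim that
\begin{equation}\label{eq_rec}
\sN(E)\leq C(m)\rho\,\sN(E)+C(m)\rho^{-m}\big(1+\sN(E-\delta)\big).
\end{equation}

Fix such $R$ and $S$. For $z\in S$ let
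\[
F(z,s)=\{y\in S\cap B_{5s}(z):\Theta(y,8\rho s)>E-\delta\}.
\]
Let $r_z$ be the largest $s\in\{R,\rho R,\rho^2R,\dots\}$ such that either $\rho s<r$, or no points of $F(z,s)$ $\rho s$-effectively span a $k$-plane. Then $r_z\geq r$. If $r_z<R$, Proposition \ref{prop_pinch} at radius $r_z/\rho$ gives $\Theta(z,r_z)\geq E-\vartheta$.

If some $z$ has $r_z=R$, put $\cD=\{z\}$. Otherwise use Vitali's lemma to select $\cD\subset S$ with disjoint balls $B_{r_z}(z)$, and apply Lemma \ref{lem_pack}. In both cases
\[
S\subset\bigcup_{z\in\cD}B_{5r_z}(z),\qquad\sum_{z\in\cD}r_z^k\leq C_RR^k.
\]
Let $z\in\cD$. If $\rho r_z<r$, then $B_{5r_z}(z)$ contains at most $C(m)\rho^{-m}$ points of $S$. Otherwise $F(z,r_z)$ is covered by $C(m)\rho^{1-k}$ balls of radius $\rho r_z$, each containing at most $\sN(E)(\rho r_z/r)^k$ of its points. The rest of $S\cap B_{5r_z}(z)$ is covered by $C(m)\rho^{-m}$ balls of radius $\rho r_z$, each containing at most $\sN(E-\delta)(\rho r_z/r)^k$ of its points. Summing over $\cD$ proves \eqref{eq_rec}.

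Choose $\rho$ with $C(m)\rho\leq1/2$. Since $\Theta\leq C$, a bounded number of iterations of \eqref{eq_rec} gives
\begin{equation}\label{eq_count}
\#S\leq C(R/r)^k\qquad\text{for every $r$-separated }S\subset Z\cap B_R(x),\quad r\leq R\leq r_1.
\end{equation}
Covering $\overline B_1$ by balls of radius $r_1$, we obtain $\Vol(B_r(Z))\leq Cr^{m-k}$.

\subsection{Rectifiability}
If $k=0$, then $Z$ is finite by \eqref{eq_count}. Otherwise let $\mu$ be the restriction of $\Ha^k$ to $Z$. By \eqref{eq_count}, $\mu$ is finite and $\mu(B_s(x))\leq Cs^k$ for $s\leq r_1$. Theorem \ref{th_beta}, Fubini's theorem and \eqref{eq_mono} give
\[
\int\int_0^{r_1}\beta_\mu(z,s)^2\frac{ds}s\,d\mu(z)\leq C\int\int_0^{r_1}W(z,2s)\frac{ds}s\,d\mu(z)<\infty.
\]
By Theorem \ref{th_at}, $Z$ is $k$-rectifiable. This completes the proof of Theorem \ref{th_main}. \qed

\section{Isolated branch points in dimension two}\label{sec_2d}

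When $m=2$, it remains to exclude that singular points accumulate at a point with fewer values. As in \cite[Chapter 5]{DS}, we prove that the blow-up is unique and then unroll the map. The following class contains both cases of Theorem \ref{th_2d} and is stable under unrolling.

\begin{definition}
A H\"older continuous map $u\in W^{1,2}(B,\A_Q(\N))$ on a disc $B\subset\C$ is a \emph{cylindrical minimizer} if, for some $\mu>0$, the map $U(z,t)=u(z)$ minimizes
\[
\int_{B\times(0,1)}e^t\big(|D_zU|^2+\mu|\partial_tU|^2\big)
\]
among $\A_Q(\N)$-valued maps with the same trace.
\end{definition}

This property passes to smaller discs, to dilations and to clusters. Since $\partial_tU=0$, minimality for a bounded weight $\mu(z)\geq0$ implies minimality for any larger constant. By Theorem \ref{th_known} and slicing, a planar minimizer is locally a cylindrical minimizer. A $0$-homogeneous minimizer on $\R^3$ has $\sing_H\subset\{0\}$, again by Theorem \ref{th_known}. Writing its energy in terms of $t=\log|x|$ and a conformal coordinate $z$ on $\mathbb S^2$, we see that its restriction to $\mathbb S^2$ is locally a cylindrical minimizer too.

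\begin{lemma}\label{lem_cyl}
A cylindrical minimizer is stationary. If it satisfies Assumption \ref{ass}, then $w$ is almost minimizing.
\end{lemma}

\begin{proof}
Multiply an inner or outer variation field by a cutoff in $t$. The term $\mu|\partial_tU|^2$ is of second order in the variation parameter, so $u$ is stationary.

For \eqref{eq_am}, let $g$ be Dir-minimizing on $B=B_s(x)$ with the trace of $w^j$. Put $\chi(t)=\min\{1,t/s,(1-t)/s\}$, and let $g_t$ be $[g,w^j]_{\chi(t)}$ minus its average. Then $g_t=g$ for $s\leq t\leq1-s$. By (F1) and the Poincar\'e inequality, $|g_t|\leq CM$ and $\int_B(|D_zg_t|^2+|\partial_tg_t|^2)\leq C\int_B|Dw^j|^2$ for a.e. $t$. Compare $u^j$ with $\sum_\ell\pt{\Pi(\eta^j+(g_t)_\ell)}$ on $B\times(0,1)$, and use \eqref{eq_taylor} on each slice. The two transition layers add an error of at most $C(1+\mu)s\int_B|Dw^j|^2$, which is allowed in \eqref{eq_am}.
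\end{proof}

\subsection{Uniqueness of the blow-up}

\begin{proposition}\label{prop_unique}
Let $m=2$ and $J=1$. Let $u$ satisfy Assumption \ref{ass} and \eqref{eq_Lambda}, with $w$ almost minimizing, and put $\kappa=\lim_{r\to0}\Theta(0,r)$. There is a non-zero, average free, $\kappa$-homogeneous Dir-minimizer $w_0$ on $\C$ such that $\G(w(z),w_0(z))=o(|z|^\kappa)$ as $z\to0$.
\end{proposition}

\begin{proof}
Here constants may depend on $u$, and $r$ is small. Since $\Theta(0,\cdot)\geq\kappa\geq\alpha$, \eqref{eq_growth} and \eqref{eq_cacc} give $\sup_{B_r}|w|^2+\int_{B_r}|Dw|^2\leq Cr^{2\kappa}$.

By \cite[Proposition 1.5]{DS}, any $g\in W^{1,2}(\mathbb S^1,\A_Q(\R^N))$ is a sum of pieces which become single valued on covers of the circle of degree $q\leq Q$. Expanding these in Fourier series, we find numbers $c_\lambda\geq0$, indexed by the discrete set of fractions $\lambda=n/q\geq0$ with $q\leq Q$, such that
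\begin{equation}\label{eq_fourier}
\int_{\mathbb S^1}|g|^2=\sum c_\lambda,\qquad\int_{\mathbb S^1}|\partial_\theta g|^2=\sum\lambda^2c_\lambda,\qquad\int_{B_1}|D\hat g|^2=\sum\lambda c_\lambda.
\end{equation}
Here $\hat g$ is the extension of $g$ obtained by extending each piece harmonically on its branched cover of the disc.

\emph{Step 1: equicontinuity.} Let $x\in B_r$ and $d(s)=\int_{B_s(x)}|Dw|^2$ for $s\leq r$. Since $\lambda\leq Q\lambda^2$, \eqref{eq_am} and \eqref{eq_fourier} give $d(s)\leq2Qs\,d'(s)+Cs^\alpha r^{2\kappa}$ for a.e. $s$. Integrating, we get $d(s)\leq C(s/r)^{\alpha'}r^{2\kappa}$ with $\alpha'=\min\{\alpha/2,1/(2Q)\}$. By Morrey's lemma, the maps $r^{-\kappa}w(r\,\cdot)$ are equicontinuous on compact sets as $r\to0$.

\emph{Step 2: decay.} Put $g_r(\theta)=r^{-\kappa}w(re^{i\theta})$, and consider the energy of Weiss type \cite{Wei}
\[
\sV(r)=r^{-2\kappa}\int_{B_r}|Dw|^2-\kappa\int_{\mathbb S^1}|g_r|^2.
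\]
Let $c_\lambda$ be the coefficients of $g_r$. For a.e. $r$, direct differentiation and \eqref{eq_am} give respectively
\[
r\sV'=-2\kappa\sV+\sum(\lambda^2-\kappa^2)c_\lambda+\int_{\mathbb S^1}|r\partial_rg_r|^2,\qquad\sV\leq\sum(\lambda-\kappa)c_\lambda+Cr^\alpha.
\]
Choose $\tau\in(0,\alpha)$ such that no $\lambda$ lies in $(\kappa,\kappa+\tau)$. Then $\lambda^2-\kappa^2\geq(2\kappa+\tau)(\lambda-\kappa)$ for all $\lambda$, and so
\begin{equation}\label{eq_weiss}
(r^{-\tau}\sV)'\geq r^{1-\tau}\int_{\mathbb S^1}|\partial_rg_r|^2-Cr^{\alpha-\tau-1}.
\end{equation}
On the other hand,
\[
\int_0^rs^{1+2\kappa}\sV(s)\,ds=(I(0,r)-\kappa)H(0,r)\geq-Cr^{2+2\kappa+\alpha}.
\]
Hence $\sV(s)\geq-Cs^\alpha$ along a sequence $s\to0$. Integrating \eqref{eq_weiss} from these radii shows that $r^{1-\tau}\int_{\mathbb S^1}|\partial_rg_r|^2$ is integrable near $0$. By the Cauchy--Schwarz inequality, $g_r$ converges in $L^2$ to some $g_0$, at rate $r^{\tau/2}$.

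If $g_0$ vanished, we would have $r^{-2}H(0,r)\leq Cr^{2\kappa+\tau}$. This is incompatible with \eqref{eq_growth} and $\Theta(0,r)\to\kappa$. So $w_0(re^{i\theta})=r^\kappa g_0(\theta)$ is a non-zero multiple of a blow-up, and it is Dir-minimizing by Lemma \ref{lem_dirmin}. By Step 1 the convergence is uniform.
\end{proof}

\subsection{Proof of Theorem \ref{th_2d}}
We show by induction on $Q$ that a cylindrical minimizer is regular in a punctured neighborhood of any given point, which we take to be $0$. If $u(0)$ has several distinct values, we apply the induction hypothesis to the clusters. Otherwise, after a dilation, Assumption \ref{ass} holds with $J=1$. If $w$ vanishes in $B_1$, which includes the case $Q=1$, then $0$ is regular. In the remaining case Lemma \ref{lem_cyl} and Proposition \ref{prop_unique} apply.

The set $\sing(w_0)$ is a cone of dimension $0$ by (F2), so $w_0$ is regular in $\C\setminus\{0\}$. Thus $\{(z,p):z\neq0,\ p\in\spt w_0(z)\}$ is a covering of $\C\setminus\{0\}$. It has at least two sheets, because $w_0$ is non-zero and average free. Its components are parametrized by $\xi\mapsto(\xi^{q_i},\gamma_i(\xi))$, $\xi\neq0$, and they carry multiplicities $n_i<Q$. By homogeneity, distinct values of $w_0(z)$ are at least $c|z|^\kappa$ apart.

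For small $z=\xi^{q_i}\neq0$, let $u_i(\xi)$ be the part of $u(z)$ within distance $c|z|^\kappa/4$ of $\eta(z)+\gamma_i(\xi)$. By Proposition \ref{prop_unique}, $u_i$ is $n_i$-valued and
\begin{equation}\label{eq_unroll}
u(z)=\sum_i\sum_{\xi^{q_i}=z}u_i(\xi),
\end{equation}
where the summands have pairwise disjoint supports. Each $u_i$ extends continuously to $0$. By conformal invariance of the energy and \eqref{eq_morrey}, it belongs to $W^{1,2}$ and has energy at most $Cs^{2\alpha}$ on discs of radius $s$. So it is H\"older continuous.

A competitor for $u_i$ on the cylinder gives, through \eqref{eq_unroll}, a competitor for $u$. In this operation the energy of the horizontal derivatives is unchanged, and $|\partial_tU|^2$ acquires the bounded weight $q_i^2|\xi|^{2q_i-2}$. Hence $u_i$ is a cylindrical minimizer. By induction it is regular in a punctured neighborhood of $0$, and by \eqref{eq_unroll} so is $u$.

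Now let $u$ be as in Theorem \ref{th_2d}. We have shown that $\sing(u)$ is discrete. Over its complement, $\{(z,p):p\in\spt u(z)\}$ is a finite covering. Repeat each component according to its multiplicity and fill in the punctures. This gives a holomorphic branched covering $\pi\colon\Sigma\to\Omega$ of degree $Q$. The map $f(z,p)=p$ extends continuously to $\Sigma$, has locally finite energy, and is harmonic outside a discrete set. It is therefore a continuous weakly harmonic map, and so it is smooth. \qed

\end{document}
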